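\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Crm}{\mathrm{C}}
\newcommand{\Lrm}{\mathrm{L}}
\newcommand{\Wrm}{\mathrm{W}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\dd}{\;\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}[1]{\overline{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rate-independent systems from random gradient flows]{Strong solutions to rate-independent systems as limits of gradient flows in random media}
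\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dry friction in a rate-independent system is usually postulated, and for nonconvex energies so is the notion of solution. We derive both, for the scalar equation $\partial R_1(\dot u)-\Delta u+W_0'(u)\ni f$ in any dimension, from the gradient flow of an elastic lattice in a random potential. As mesh size and viscosity tend to zero, with no relation between them, the flow converges almost surely to the strong solution if $W_0$ is mildly nonconvex. For general $W_0$ and increasing loads it converges to the evolution that jumps as late as possible. At fixed viscosity the limit is a viscous regularization of the same equation. The main step is the existence of a deterministic force--velocity law with a sharp depinning transition: there is no phase between pinning and motion at positive speed. We also show that arbitrarily weak potential wells produce nonzero friction.
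\end{abstract}

\maketitle

\section{Introduction}

Hysteresis in plasticity, magnetism and phase transformations is commonly described by rate-independent systems, in which the dissipated energy depends on the path of the state but not on its speed; see~\cite{MR}. The standard scalar example is
\[
  \partial R_1(\dot u)-\Delta u+W_0'(u)\ni f,\qquad u\colon[0,T]\times\Omega\to\R,
\]
with $R_1$ convex and positively $1$-homogeneous. Rindler, Schwarzacher and S\"uli~\cite{RSS} proved that this problem and its vectorial analogue have unique regular strong solutions when $W_0$ is mildly nonconvex. They were motivated by the question of which solution concept describes a real system. Energetic solutions~\cite{MT} cross an energy barrier as soon as this pays off, a behaviour called \emph{foresight} in~\cite{RSS}. Strong solutions and vanishing-viscosity limits~\cite{MRS12,MRS16,MZ,RSV} do not.

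The equation cannot decide this question, since $R_1$ is itself phenomenological. The usual explanation of dry friction is fast viscous relaxation in a rugged energy landscape. One would therefore like to start from such a landscape and let a limit process produce both $R_1$ and the solution. We do this for the standard model of an elastic medium with quenched disorder~\cite{Fisher}, the gradient flow
\begin{equation}\label{eq:micro}
  \lambda\dot u-\Delta_hu+W_0'(u)+g_{x/h}\Bigl(\frac{u}{h^2}\Bigr)=f\qquad\text{on }\Omega_h:=\Omega\cap h\Z^d,
\end{equation}
with $u=0$ outside $\Omega$ and $u(0)=u_0$. Here $\Delta_h$ is the nearest-neighbour Laplacian, $\lambda>0$ is a viscosity, and the $g_X$ are independent random pinning forces. There is no dry friction in~\eqref{eq:micro}. We denote its solution by $u_{h,\lambda}$ and prove that:
\begin{itemize}
\item the medium has a deterministic force--velocity law with sharp thresholds $F_-\le F_+$;
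\item as $(h,\lambda)\to(0,0)$, the limit is the strong solution for $R_1(v)=\max\{F_+v,F_-v\}$;
\item for nonconvex energies the limit has no foresight;
\item at fixed $\lambda$, the limit is an equation of the type used in the vanishing-viscosity method.
\end{itemize}

Friction has been derived from wiggly energies for ordinary differential equations~\cite{ACJ,Mielke12} and for a one-dimensional chain of bistable springs~\cite{MTr}. The closest result in higher dimensions that we know is due to Feldman and Huang~\cite{FH}, who obtain a pinned boundary condition from Neumann data that are periodic in $u$. In random media, pinning is known for small forces~\cite{DDS}, including zero-mean obstacles in one dimension~\cite{DJ}, and positive speed is known for large forces~\cite{DS}. Bodineau and Teixeira~\cite{BT} gave a finite-size criterion for positive speed and showed that it is sharp for a Lipschitz interface model. A rate-independent evolution takes place exactly at the threshold, so bounds for small and large forces do not identify it. To our knowledge, neither the sharpness of the transition nor the continuum limit was known for~\eqref{eq:micro}.

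The proof combines several known ideas. Statistical tilt symmetry is classical in physics~\cite{NF} and was used rigorously for ground states in~\cite{DEHP}. Obstacle problems serve as cell problems in~\cite{CSW}. Our multiscale argument is in the spirit of~\cite{BT}. Viscosity solutions for equations with dry friction were developed in~\cite{CDS,CD}. The new observation is that tilt symmetry forces every lattice site to have so little influence that the theorem of Bourgain, Kahn, Kalai, Katznelson and Linial~\cite{BKKKL} excludes macroscopic fluctuations.

\subsection{Strong solutions}

For a maximal monotone graph $\mathfrak b$ on $\R$ consider
\begin{equation}\label{eq:PDE}
  \mathfrak b(\dot u)-\Delta u+W_0'(u)\ni f\quad\text{in }(0,T)\times\Omega,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0 .
\end{equation}
A \emph{strong solution} is a function $u\in\Crm([0,T]\times\cl\Omega)\cap\Lrm^2(0,T;\Wrm^{2,2}(\Omega))$ with $\dot u\in\Lrm^2(0,T;\Lrm^{\max\{2,d\}}(\Omega))$ that attains the initial and boundary values and satisfies the inclusion almost everywhere. For $\mathfrak b=\partial R_1$ and Lipschitz loads, this class contains the scalar solutions constructed in~\cite{RSS}.

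\subsection{Motivating example}

Omit the Laplacian in~\eqref{eq:micro} and take $g(r)=a\sin 2\pi r$ with $a>0$. Under a constant force $F$, the solution of $\partial_\tau U+g(U)=F$ is trapped if $|F|\le a$, and otherwise has mean speed $\sqrt{F^2-a^2}$. The averaged equation is~\eqref{eq:PDE} without $\Delta u$ and with
\[
  \mathfrak b(v)=\operatorname{Sgn}(v)\sqrt{a^2+\lambda^2v^2}.
\]
As $\lambda\to0$ this becomes dry friction, with the largest pinning force as its threshold.

In~\eqref{eq:micro}, moving one site by $h^2$ changes both the pinning force and $\Delta_hu$ by order one. The sites cannot all sit where their pinning force is largest, and the release of one site may release many others. The threshold is then a collective quantity whose existence has to be proved.

\subsection{Assumptions}

\begin{enumerate}[({A}1)]
\item The functions $g_X\colon\R\to[-G,G]$, $X\in\Z^d$, $d\ge1$, are independent, identically distributed, and Lipschitz with a deterministic constant. For each $r\in\R$, $g_0(\cdot+r)$ has the same law as $g_0$.
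\item $\Omega\subset\R^d$ is a bounded $\Crm^{1,1}$ domain, with $\Lrm^2$-Poincar\'e constant $C_P(\Omega)$.
\item $W_0\in\Crm^3(\R)$ and $rW_0'(r)\ge-C|r|$.
\item $f$ is Lipschitz on $[0,T]\times\cl\Omega$, and $u_0\in\Wrm^{1,2}_0(\Omega)$ with $\Delta u_0\in\Lrm^\infty(\Omega)$.
\end{enumerate}
These are in force throughout. No mixing in $r$ is required, so periodic forces with independent uniform phases are included. Some statements also use the mild convexity condition of~\cite{RSS},
\begin{equation}\label{eq:mild}
  W_0''\ge-\mu,\qquad 0\le\mu\, C_P(\Omega)^2<1 .
\end{equation}

\subsection{Main results}

On $\Z^d$ we write $\Delta U(X):=\sum_{|Y-X|=1}(U(Y)-U(X))$ and
\[
  \Ncal U:=\partial_\tau U-\Delta U+g_X(U).
\]
For $F\in\R$, let $U^F$ be the solution in $\ell^\infty(\Z^d)$ of $\Ncal U=F$, $U(0)=0$.

\begin{theorem}\label{thm:law}
There is a deterministic maximal monotone graph $\beta$ with $\emptyset\neq\beta(v)\subset[v-G,v+G]$ such that, with $[F_-,F_+]:=\beta(0)$, the following holds almost surely for all $F$ and $X$:
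\begin{enumerate}[(i)]
\item every limit point $v$ of $U^F(\tau,X)/\tau$ as $\tau\to\infty$ satisfies $F\in\beta(v)$;
\item $\sup_\tau U^F(\tau,X)<\infty$ if $F<F_+$, and $\inf_\tau U^F(\tau,X)>-\infty$ if $F>F_-$.
\end{enumerate}
\end{theorem}

Thus the lattice is pinned for $F_-<F<F_+$ and moves at a speed bounded away from zero for $F\notin[F_-,F_+]$. We set
\[
  R_1(v):=\max\{F_+v,F_-v\},\qquad \beta_0:=\partial R_1,\qquad \beta_\lambda(v):=\beta(\lambda v)\quad(\lambda>0).
\]
The next three theorems hold on a single event of probability one, for all data at once.

\begin{theorem}\label{thm:strong}
Let $u_0$ be stable, that is, $F_-\le\Delta u_0-W_0'(u_0)+f(0)\le F_+$.
\begin{enumerate}[(i)]
\item Under~\eqref{eq:mild}, problem~\eqref{eq:PDE} with $\mathfrak b=\partial R_1$ has a unique strong solution $u$, and
\begin{equation}\label{eq:conv}
  \max_{[0,T]\times\Omega_h}|u_{h,\lambda}-u|\to0\qquad\text{as }(h,\lambda)\to(0,0).
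\end{equation}
\item For general $W_0$, \eqref{eq:conv} holds for any strong solution $u$ such that~\eqref{eq:mild} holds on the range of $u$.
\end{enumerate}
\end{theorem}

In (ii), $W_0$ may have an arbitrarily deep well outside the range of $u$. An energetic solution would jump into it, but the lattice does not. For increasing loads we can also follow the limit through its jumps.

\begin{theorem}\label{thm:jump}
Let $f(\cdot,x)$ be strictly increasing for every $x\in\cl\Omega$, and let $\operatorname{ess\,inf}(\Delta u_0-W_0'(u_0)+f(0))>F_-$. Define $m(t)$ as the pointwise infimum of
\[
  \mathcal S(t):=\bigl\{w\in\Crm(\cl\Omega):\ w\ge u_0,\ \ \Delta w-W_0'(w)+f(t)\le F_+\text{ in distributions}\bigr\}.
\]
Then $m$ is nondecreasing, and $m(t+)=m(t)$ for all but countably many $t\in(0,T)$. At each such time, $u_{h,\lambda}(t)\to m(t)$ uniformly as $(h,\lambda)\to(0,0)$.
\end{theorem}

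The limit stops at the first configuration that can bear the load. This is the behaviour advocated in~\cite[Section~1.2]{RSS}, and $m$ is the analogue of the obstacle solutions of~\cite{FKP}.

\begin{theorem}\label{thm:visc}
Fix $\lambda>0$. Every sequence $h\to0$ has a subsequence along which $u_{h,\lambda}$ converges uniformly to a strong solution of~\eqref{eq:PDE} with $\mathfrak b=\beta_\lambda$. Under~\eqref{eq:mild} this solution is unique, and the whole family converges.
\end{theorem}

\begin{remark}
Write $\beta=\partial R$ with $R(0)=0$. Then $R$ grows quadratically, and $\beta_\lambda$ is the subdifferential of $\lambda^{-1}R(\lambda\,\cdot)$, which decreases to $R_1$ as $\lambda\downarrow0$. This is the type of regularization assumed in~\cite{MRS12,MRS16}.
\end{remark}

The last theorem shows that friction does appear.

\begin{theorem}\label{thm:pos}
\begin{enumerate}[(i)]
\item If $|\int_0^rg_0|\le C$ for all $r$, with $C$ deterministic, then $F_-\le0\le F_+$.
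\item If $g_0(r)=a\sin2\pi(r-\xi)$ with $a>0$ and $\xi$ uniform on $[0,1]$, then $F_+=-F_-\ge a-2d$.
\item Let $\gamma$ be Lipschitz and supported in $[0,1]$, with $\int\gamma=0$ and $\gamma(r)\le-\kappa r$ on $[0,a]$ for some $\kappa,a>0$. Let $g_0=\sum_i\gamma(\cdot-s_i)$, where $(s_i)$ is a stationary renewal process whose spacings are $1$ plus an exponential variable of rate $\rho>0$. Then $F_+>0$ in every dimension.
\end{enumerate}
\end{theorem}

\begin{remark}
The proofs use the maximum principle and the lattice structure. We do not treat vector-valued $u$, disorder on a continuum, or the joint limit $(h,\lambda)\to(0,0)$ across jumps under nonmonotone loads.
\end{remark}

\section{Formal estimates}

This section explains the argument and is not used later.

\subsection{Tilting}
In the variables $X=x/h$, $\tau=t/(\lambda h^2)$, $U=u/h^2$, equation~\eqref{eq:micro} reads $\Ncal U=f-W_0'(u)$. A smooth macroscopic profile looks locally like $\theta(X)+v\tau$, where $\theta$ is quadratic and has a slope of order $1/h$. Subtracting $\theta$ shifts the argument of each $g_X$, which does not change the law of the medium, and adds $\Delta\theta$ to the force. So the local behaviour should depend only on the speed $v$ and the total force $F$. On a cube of side $L$ we must decide whether the solution runs ahead of $v\tau$ or lags behind it by order $L^2$.

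\subsection{The influence of one site}
Replacing one $g_Z$ may trigger an avalanche of macroscopic size. However, its effect is bounded by that of a point force $\pm2G$ at $Z$, and tilting by a Green function removes this force. Hence the \emph{law} of a rescaled average of $U$ moves by only $O(1/n)$, where $n\sim L^d$. By~\cite{BKKKL}, a quantity that fluctuates must have a coordinate of influence at least of order $(\log n)/n$. The answer to the above question is therefore asymptotically deterministic.

\subsection{Changing the scale}
The answer might still depend on $L$. Consider a cube of side $KL$ in which all subcubes of side $L$ behave typically, except for one cluster. The force exerted by this cluster can be carried by bending the profile, at a cost in height of $O(KL^2)\ll(KL)^2$. Failure at the larger scale thus requires two independent failures at the smaller one.

\section{Existence of the friction law}\label{sc:law}

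In this section we prove Theorem~\ref{thm:law}. The reflection $U\mapsto-U$, $g_X(r)\mapsto-g_X(-r)$, $(v,F)\mapsto(-v,-F)$ preserves (A1). Every statement therefore has a reflected version, which we use freely.

\subsection{Cell problems}

The parabolic boundary of $[\tau_1,\tau_0]\times B$, with $B\subset\Z^d$ finite, consists of the initial time and of the outer neighbours of $B$. We use the following comparison principle. If $U,V$ are Lipschitz in time, $U\le V$ on the parabolic boundary, and $\Ncal U\le\Ncal V$ almost everywhere on $\{U>V\}$, then $U\le V$. It follows from Gronwall's lemma for $\sum_B(U-V)_+$.

Let $B_L:=\{X\in\Z^d:|X|_\infty<L\}$ for integers $L\ge1$. Given $v,F$, let $A\ge1$ satisfy $A>|v|+|F|+G$. Let $U_L$ solve $\Ncal U_L=F$ in $(0,\infty)\times B_L$, with $U_L=v\tau$ on the parabolic boundary. Comparison with $v\tau\pm\frac A2(L^2-X_1^2)$ gives $|U_L-v\tau|\le AL^2$. Set
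\[
  p_L^\pm(v,F;\eps):=\Pbb\Bigl(\sup_{[0,L^2/|v|)\times B_L}\pm(U_L-v\tau)>\eps L^2\Bigr),
\]
where $L^2/0:=\infty$. Let $\Gcal^\pm$ be the set of $(v,F)$ such that, for every $\eps>0$, $p_L^\pm(v,F;\eps)$ decays faster than any power of $L$.

For deterministic $Z\in\Z^d$ and $\theta\colon\Z^d\to\R$, the \emph{tilted medium}
\[
  g^{Z,\theta}_X(r):=g_{Z+X}\bigl(r+\theta(Z+X)\bigr)
\]
has the same law as $g$, by (A1). Call $(Z,\theta)$ \emph{good} (for $L,v,F,\eps$) if in this medium $U_L\le v\tau+\eps L^2$ up to time $L^2/|v|$. This event depends only on the sites in $Z+B_L$ and fails with probability $p_L^+(v,F;\eps)$. Comparing $U-\theta$ with $U_L$ in the tilted medium gives the following.

\begin{lemma}\label{lem:good}
Let $(Z,\theta)$ be good, $0\le\tau_0-\tau_1\le L^2/|v|$, and $\Theta:=\theta+v(\tau-\tau_1)$. Suppose that $U\le\Theta$ on the parabolic boundary of $[\tau_1,\tau_0]\times(Z+B_L)$, and that $\Ncal U+\Delta\theta\le F$ almost everywhere on $\{U>\Theta-AL^2\}$. Then $U\le\Theta+\eps L^2$ in this cylinder.
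\end{lemma}

We also need the solution $\widehat U_L=v\tau+w_L$ of the obstacle problem
\[
  w_L\ge0,\qquad \Ncal\widehat U_L\ge F,\qquad \Ncal\widehat U_L=F\ \text{ on }\{w_L>0\},
\]
in $(0,\infty)\times B_L$, with $w_L=0$ at time $0$ and outside $B_L$. It exists, since it solves a Lipschitz ordinary differential equation constrained to an orthant. By comparison, $U_L\le\widehat U_L$, and $\widehat U_L$ is the least $V\ge v\tau$ with $\Ncal V\ge F$. In particular, $w_L$ is nondecreasing in time if $v=0$.

On $\{w_L=0\}$ we have $\Delta w_L\ge0$ and, almost everywhere, $\partial_\tau w_L=0$. Hence $|\partial_\tau w_L-\Delta w_L|\le A$ in $B_L$, and $0\le w_L\le AL^2$. Odd reflection across the faces and Lemma~\ref{lem:heat} in the Appendix yield
\begin{equation}\label{eq:mod}
  |w_L(\tau,X)-w_L(\sigma,Y)|\le CAL^2\Bigl(\frac{|X-Y|+|\tau-\sigma|^{1/2}}{L}\Bigr)^{1/2}.
\end{equation}

\subsection{Concentration}

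Let $E$ be an event in a product of $n$ copies of a probability space. The influence $I_Z(E)$ is the probability that the conditional probability of $E$, given all coordinates other than $Z$, lies strictly between $0$ and $1$. The theorem of~\cite{BKKKL}, proved for general product spaces in~\cite{GJN}, states that
\begin{equation}\label{eq:KKL}
  \max_ZI_Z(E)\ge c\,\min\{\Pbb(E),1-\Pbb(E)\}\,\frac{\log n}{n}
\end{equation}
with an absolute constant $c>0$.

\begin{lemma}\label{lem:conc}
For all $v,F$ we have $\sup_{\tau,X}L^{-2}\,\Ebb|w_L(\tau,X)-\Ebb w_L(\tau,X)|\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$. Let $Q$ be a lattice cube of side $\lceil\delta L\rceil$ containing $X$, and put
\[
  S:=\frac{1}{L^2|Q|}\sum_{Y\in Q}w_L(\tau,Y).
\]
This is a function of $n=|B_L|$ independent variables. Fix $Z\in B_L$, and define $w_L^\pm$, $S^\pm$ in the same way with the force $F\pm2G\mathbf 1_{\{Z\}}$. By comparison, $S$ stays in $[S^-,S^+]$ when $g_Z$ is replaced by any other admissible function. So for each $y\in\R$,
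\[
  I_Z(\{S>y\})\le\Pbb(S^-\le y<S^+)=\Pbb(S^+>y)-\Pbb(S^->y).
\]

Let $\theta\ge0$ solve $-\Delta\theta=2G\mathbf 1_{\{Z\}}$ in $B_L$, with $\theta=0$ outside. The row sums of the Green function of $B_L$ are at most $L^2/2$, so $\sum\theta\le GL^2$. The minimality of the obstacle solutions gives
\[
  w_L^+[g]\le w_L[g^{0,\theta}]+\theta,\qquad w_L[g^{0,-\theta}]\le w_L^-[g]+\theta,
\]
where the bracket indicates the medium. Both tilted media have the law of $g$. With $s:=G/|Q|$ we obtain $\Pbb(S^+>y)\le\Pbb(S>y-s)$ and $\Pbb(S^->y)\ge\Pbb(S>y+s)$. These bounds do not depend on $Z$, so~\eqref{eq:KKL} gives
\[
  c\,\min\{\Pbb(S>y),\Pbb(S\le y)\}\,\frac{\log n}{n}\le\Pbb(y-s<S\le y+s).
\]
Integrating in $y$, we find
\[
  \Ebb|S-\operatorname{median}S|\le\frac{2sn}{c\log n}\le\frac{C\delta^{-d}}{\log n}.
\]
By~\eqref{eq:mod}, $|S-L^{-2}w_L(\tau,X)|\le CA\delta^{1/2}$. Let $L\to\infty$ and then $\delta\to0$.
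\end{proof}

\subsection{Passing to larger scales}

Let $L'=KL$ be an integer with $K\ge1$. Let $\chi\colon\Z\to\R$ be even, with $\chi(0)=0$ and with second difference equal to $1$ for $|j|\le4L$ and to $0$ otherwise. Then $0\le\chi(j)\le5L|j|$. With $C_0:=20d+19$ and $|b|\le2L'$, define
\[
  \phi_b(X):=C_0ALL'-A\chi(X_1-b)-A\sum_{i=1}^d\bigl(\chi(X_i-L')+\chi(X_i+L')\bigr).
\]
For $|X|_\infty\le L'$ we have
\begin{equation}\label{eq:phi}
\begin{gathered}
  4AL^2\le\phi_b\le\frac{C_0A}{K}L'^2,\qquad\Delta\phi_b\le0,\\
  \Delta\phi_b\le-A\quad\text{if }|X_1-b|\le4L\text{ or }|X|_\infty\ge L'-4L .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:step}
Let $0<\eps\le1$, $v'\ge v+8\eps|v|$ and $F'\le F-16d\eps$, and assume also $A>|v'|+|F'|+G$. Then
\[
  p^+_{L'}\Bigl(v',F';\frac{C_0A}{K}\Bigr)\le\bigl(CK^{d+1}N\,p_L^+(v,F;\eps)\bigr)^2,
\]
where $C=C(d)$, $N:=1+K^2(v'-v)/(\eps|v'|)$ if $v'\ne0$, and $N:=1$ if $v'=0$.
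\end{lemma}

\begin{proof}
Put $T^*:=8\eps L^2/(v'-v)\le L^2/|v|$, with $T^*=\infty$ if $v'=v=0$. Take a grid in $\Z^d$, of mesh comparable to $L$, that comes within distance $L/2$ of every site. Call a grid point $Z\in B_{L'}$ \emph{bad} if $(Z,\theta)$ fails to be good for one of the functions
\[
  \theta=\phi_b+v'\tau_1+8\eps|X-Z|^2-4\iota\eps L^2 .
\]
Here $b\in L\Z$ with $|b|\le2L'$, $\iota\in\{0,1\}$, and $\tau_1\in[0,L'^2/|v'|)$ is zero or a multiple of $T^*/2$. There are at most $CKN$ such functions and $CK^d$ grid points. Grid points at $\ell^\infty$-distance at least $2L$ are bad independently. So, outside an event of the asserted probability, there is an admissible $b$ such that $|Z_1-b|\le3L$ for all bad $Z$.

Let $U$ be the cell solution for $(L',v',F')$ and $\Phi:=\phi_b+v'\tau$. By~\eqref{eq:phi} it suffices to show that $U<\Phi$ for $\tau<L'^2/|v'|$. Suppose that there is a first contact $(\tau_0,X_0)$. There we have $v'\le\Delta\phi_b(X_0)+G+F'$, so $\Delta\phi_b(X_0)>-A$. By~\eqref{eq:phi}, a grid point $Z$ with $|X_0-Z|\le L/2$ is not bad, and $Z+B_L\subset B_{L'}$.

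If $\tau_0\ge T^*/2$, choose $\iota=0$ and $\tau_1$ with $T^*/2\le\tau_0-\tau_1<T^*$. Otherwise choose $\iota=1$ and $\tau_1=0$. The function $\Theta$ of Lemma~\ref{lem:good} is
\[
  \Theta=\Phi+8\eps|X-Z|^2-(v'-v)(\tau-\tau_1)-4\iota\eps L^2 .
\]
In both cases $\Theta\ge\Phi\ge U$ on the lateral boundary up to time $\tau_0$. Also $\Theta\ge U$ at time $\tau_1$; for $\iota=1$ this uses $U(0)=0$ and $\phi_b\ge4L^2$. Since $F'+\Delta\theta\le F$, the lemma gives $U\le\Theta+\eps L^2$. But $\Theta\le\Phi-2\eps L^2$ at $(\tau_0,X_0)$, a contradiction.
\end{proof}

\begin{lemma}[Finite-size criterion]\label{lem:crit}
For $M,\eta>0$ there are $\eps_0,p_0>0$ with the following property. If $|v|,|F|\le M$ and $p_L^+(v,F;\eps_0)\le p_0$ for one $L$, then $(v',F')\in\Gcal^+$ for all $v'\ge v+\eta|v|$ and $F'\le F-\eta$.
\end{lemma}

\begin{proof}
We may assume $\eta\le1$ and take $A=3M+G+2$. For a large integer $K_0$ set $\eps_0:=C_0A/K_0$, $(L_0,v_0,F_0):=(L,v,F)$, and
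\begin{gather*}
  K_k:=2^kK_0,\qquad L_{k+1}:=K_kL_k,\qquad\eps_{k+1}:=C_0A/K_k,\\
  v_{k+1}:=v_k+8\eps_k|v_k|,\qquad F_{k+1}:=F_k-16d\eps_k .
\end{gather*}
Since $\sum\eps_k=3\eps_0$, we can fix $K_0$, independently of $L,v,F$, such that $\eps_0\le1/16$, $v_k\le v+\eta|v|$ and $F_k\ge F-\eta$ for all $k$. By Lemma~\ref{lem:step}, the numbers $q_k:=p^+_{L_k}(v_k,F_k;\eps_k)$ satisfy $q_{k+1}\le(CK_k^{d+3}q_k)^2$. Therefore
\[
  2^{-k}\log q_k\le\log p_0+\sum_{j\ge0}2^{-j}\log(CK_j^{d+3})\le-1
\]
if $p_0$ is small.

Given $(v',F')$ and $L_{k+1}\le L'<L_{k+2}$, apply Lemma~\ref{lem:step} from $(L_k,v_k,F_k,\eps_k)$ to $(L',v',F')$, with a larger constant $A'$ if necessary. It gives $p^+_{L'}(v',F';C_0A'/K_k)\le C^{k+1}\exp(-2^k)$, with $C$ independent of $k$. As $\log L'\le C(1+k^2)$, the claim follows.
\end{proof}

\subsection{A dichotomy}

For fixed $(v,F)$ let
\[
  M_L:=L^{-2}\sup\bigl\{\Ebb w_L(\tau,X):\ \tau<L^2/|v|,\ X\in B_L\bigr\}.
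\]

\begin{lemma}\label{lem:dich}
\begin{enumerate}[(i)]
\item Suppose $\liminf M_L=0$, and let $F'<F$. Then $(v',F')\in\Gcal^+$ for all $v'>v$, and also for $v'=0$ if $v=0$.
\item Suppose $\liminf M_L>0$, and let $F'>F$. If $v\ne0$, then $(v',F')\in\Gcal^-$ for all $v'<v$. If $v=0$, then $(v',F')\in\Gcal^-$ for some $v'>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By~\eqref{eq:mod}, the supremum of $w_L$ up to time $L^2/|v|$ is within $\eps L^2/2$ of its maximum over a set of points whose number is bounded in $L$. For $v=0$ we use monotonicity and take these points at $\tau=\infty$. Since $w_L\ge0$ and $U_L\le\widehat U_L$, Markov's inequality gives $\liminf p_L^+(v,F;\eps)=0$ for every $\eps>0$. Apply Lemma~\ref{lem:crit}.

(ii) By Lemma~\ref{lem:conc} and~\eqref{eq:mod}, there are $c\in(0,1)$ and deterministic $X_L\in B_L$, $\tau_L$, $\sigma_L$ such that the event
\[
  E_L:=\bigl\{w_L(\tau,X)\ge cL^2\ \text{ for }\tau_L\le\tau\le\tau_L+\sigma_L,\ |X-X_L|\le cL\bigr\}
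\]
has probability tending to $1$. If $v\ne0$, we take $\tau_L\le L^2/|v|$, $\sigma_L=cL^2$, and set $\tilde v:=v$. If $v=0$, monotonicity allows $\sigma_L=\tau_L\ge L^2$, and we set $\tilde v:=cL^2/(3\tau_L)\in(0,1)$. In both cases
\begin{equation}\label{eq:slack}
  0\le(\tilde v-v)(\tau_L+\sigma_L)<cL^2 .
\end{equation}

Increase $A$ by $1$, fix an integer $K$, and put $L':=KL$ and $\Phi:=\tilde v\tau-\phi_0$. Let $Z$ range over the points in $B_{L'}$ of a grid of mesh $\lfloor cL/\sqrt d\rfloor$. Let $\tau_1$ range over the multiples of $\sigma_L$ in $[-\tau_L-\sigma_L,L'^2/|\tilde v|]$. The number of pairs $(Z,\tau_1)$ is bounded in $L$. So, with probability tending to $1$, $E_L$ holds in all the media $g^{Z,\theta}$ with $\theta=\Phi(\tau_1,\cdot)$.

On this event, we claim that the cell solution $U$ for $(L',\tilde v,F)$ stays above $\Phi$ up to time $L'^2/|\tilde v|$. At a first contact $(\tau_0,X_0)$ we would have $|X_0|_\infty<L'-4L$, as in Lemma~\ref{lem:step}. Choose $Z$ and $\tau_1$ with $|X_0-Z-X_L|\le cL$ and $\tau_L\le\tau_0-\tau_1\le\tau_L+\sigma_L$. Then $Z+B_L\subset B_{L'}$. Consider
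\[
  V(\sigma,X):=U(\tau_1+\sigma,Z+X)-\Phi(\tau_1,Z+X),\qquad \max\{0,-\tau_1\}\le\sigma\le\tau_0-\tau_1 .
\]
Since $\Delta\Phi\ge0$, we have $\Ncal V\ge F$ in the tilted medium, and $V\ge\tilde v\sigma\ge v\sigma$. Moreover $V\ge\widehat U_L$ at the first time at which $V$ is defined. For $\tau_1\ge0$ this is clear. For $\tau_1<0$ it holds because $V=\phi_0+\tilde v\sigma$ at $\sigma=-\tau_1$, while $w_L\le AL^2$. Comparison gives $V\ge\widehat U_L$. At the contact point this reads
\[
  \tilde v(\tau_0-\tau_1)\ge v(\tau_0-\tau_1)+cL^2,
\]
contrary to~\eqref{eq:slack}.

Hence $p^-_{KL}(\tilde v,F;C_0A/K)\to0$ as $L\to\infty$, for every $K$. Now apply the reflected Lemma~\ref{lem:crit} with a small $\eta<1$. Its constants do not depend on $\tilde v$, and its loss of speed is only $\eta|\tilde v|$. This proves both assertions.
\end{proof}

Define
\begin{align*}
  \beta^-(v)&:=\sup\{F:(v',F)\in\Gcal^+\text{ for some }v'<v\},\\
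  \beta^+(v)&:=\inf\{F:(v',F)\in\Gcal^-\text{ for some }v'>v\},
\end{align*}
and $F_\pm:=\beta^\pm(0)$. Both functions are nondecreasing, $\beta^-$ is left-continuous and $\beta^+$ is right-continuous. Comparison with $v\tau$ shows that $\beta^-(v)\ge v-G$ and $\beta^+(v)\le v+G$. Lemma~\ref{lem:dich}, applied to a nonzero $v\in(v_1,v_2)$, shows that every $F$ satisfies $F\le\beta^-(v_2)$ or $F\ge\beta^+(v_1)$. Thus
\begin{equation}\label{eq:order}
  \beta^+(v_1)\le\beta^-(v_2)\qquad\text{for }v_1<v_2 .
\end{equation}
Furthermore,
\begin{equation}\label{eq:member}
  (v,F)\in\Gcal^+\ \text{ if }F<\beta^-(v),\qquad\qquad(0,F)\in\Gcal^+\ \text{ if }F<F_+ .
\end{equation}
The first statement follows from Lemma~\ref{lem:crit}. For the second, apply Lemma~\ref{lem:dich} to $(0,\tilde F)$ with $F<\tilde F<F_+$. Case (ii) would give $F_+\le\tilde F$, so case (i) holds.

\subsection{Testing with smooth functions}

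Set $\beta_\lambda^\pm(v):=\beta^\pm(\lambda v)$ for $\lambda>0$. Let $\beta_0^\pm(v)$ equal $F_+$ for $v>0$, $F_-$ for $v<0$, and $F_\pm$ for $v=0$.

Call $(Z,\theta)$ an \emph{$L$-pair} if $|Z|\le L^3$ and $\theta$ is a polynomial of degree at most two in $X-Z$ with coefficients in $L^{-1}\Z\cap[-L^5,L^5]$. The number of $L$-pairs is polynomial in $L$. By the Borel--Cantelli lemma, almost surely the following holds: for all rational $(v,F)\in\Gcal^+$ and rational $\eps>0$, every $L$-pair is good once $L$ is large. Until the end of Section~\ref{sc:conv} we fix a medium with this property and its reflected version.

\begin{lemma}\label{lem:touch}
Let $h_n\to0$, $0<\lambda_n\to\lambda\in[0,\infty)$, $c_n\to0$, and $(t_n,x_n)\to(t_0,x_0)$ with $x_n\in h_n\Z^d$. Let $\psi\in\Crm^2$, $r>0$ and $q\in\R$. For $t_n-r\le t\le t_n$ and lattice points $|x-x_n|\le r$, suppose that $u_n$ is Lipschitz in time, that $u_n\le\psi+c_n$ with equality at $(t_n,x_n)$, and that
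\[
  \lambda_n\dot u_n-\Delta_{h_n}u_n+g_{x/h_n}(u_n/h_n^2)\le q\qquad\text{a.e.\ on }\{u_n>\psi-r\}.
\]
Then $\Delta\psi+q\ge\beta_\lambda^-(\dot\psi)$ at $(t_0,x_0)$.
\end{lemma}

\begin{proof}
Derivatives of $\psi$ are evaluated at $(t_0,x_0)$. Suppose that the conclusion fails. By~\eqref{eq:member} and left-continuity, there is a rational $(v,F)\in\Gcal^+$ with $\Delta\psi+q<F$ such that either
\[
  \text{(I)}\quad0\ne v<\lambda\dot\psi\qquad\text{or}\qquad\text{(II)}\quad v=0<\dot\psi .
\]
Choose a rational $\eps>0$ with $\Delta\psi+q+8d\eps<F$ and, in case (I), $v+4\eps|v|<\lambda\dot\psi$. Let $L:=\lceil h_n^{-1/2}\rceil$ and $Z:=x_n/h_n$. Write $U:=h_n^{-2}u_n$ and $\Psi:=h_n^{-2}(\psi+c_n)$ in the variables $\tau=(t-t_n)/(\lambda_nh_n^2)$, $X=x/h_n$.

Put $\tau_1:=-L^2/|v|$ in case (I) and $\tau_1:=-8\eps L^2/(\lambda_n\dot\psi)$ in case (II). The interval $[\tau_1,0]$ has macroscopic length $O(h_n)$. So, for large $n$ and $|X-Z|_\infty\le L$,
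\begin{gather*}
  \Psi(\tau,X)\le\Psi(0,X)+v\tau\quad\text{for }\tau_1\le\tau\le0,\\
  \Psi(\tau_1,X)\le\Psi(0,X)+v\tau_1-4\eps L^2 .
\end{gather*}
By Taylor's theorem and rounding, there is an $L$-pair $(Z,\theta)$ with $\Delta\theta=\Delta\psi+8d\eps+o(1)$ and
\[
  \theta(X)=\Psi(0,X)+v\tau_1+4\eps|X-Z|^2-3\eps L^2+o(L^2)\qquad\text{for }|X-Z|_\infty\le L .
\]
Then $\Theta=\theta+v(\tau-\tau_1)$ satisfies $\Theta\ge\Psi\ge U$ on the parabolic boundary of $[\tau_1,0]\times(Z+B_L)$. Inside, $U>\Theta-AL^2$ implies $u_n>\psi-r$, because $h_n^2L^2\to0$. Lemma~\ref{lem:good} gives $U(0,Z)\le\Psi(0,Z)-2\eps L^2+o(L^2)$, contradicting $U(0,Z)=\Psi(0,Z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:law}}

Let $F<\beta^-(v)$. Choose $v'<v$ and $\eta>0$ with $F+2d\eta<\beta^-(v')$ and $v'+\eta<v$. Put
\[
  u_h(t,x):=h^2U^F(t/h^2,x/h),\qquad\psi(t,x):=v't+\eta(1+|x|^2).
\]
Since $|u_h|\le(|F|+G)t$, a first contact of $u_h$ with $\psi$ at a time $t\le1$ lies in a fixed compact subset of $(0,1]\times\R^d$. By Lemma~\ref{lem:touch} there is no such contact for small $h$. Hence $\limsup_{\tau\to\infty}U^F(\tau,X)/\tau<v$. By reflection, $F>\beta^+(v)$ implies $\liminf_{\tau\to\infty}U^F(\tau,X)/\tau>v$.

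In particular $\beta^-\le\beta^+$. Together with~\eqref{eq:order} and the one-sided continuity, this shows that $\beta(v):=[\beta^-(v),\beta^+(v)]$ is a maximal monotone graph, and (i) follows.

For (ii), let $F<F_+$. Choose rational $F'<F_+$ and $\eps\in(0,1/4)$ with $F+16d\eps<F'$, so that $(0,F')\in\Gcal^+$ by~\eqref{eq:member}. We claim that $U^F<\Phi:=4\eps|X|^2+M$ for all time if $M$ is large. Otherwise there is a first contact $(\tau_0,Z)$. Set $L:=\lfloor\frac12\max\{|Z|_\infty,\sqrt M\}\rfloor$. Then $\Phi\ge4\eps L^2$ for $|X-Z|_\infty\le L$. Take an $L$-pair with
\[
  \theta=\Phi+4\eps|X-Z|^2-3\eps L^2+O(L),\qquad\Delta\theta=16d\eps+O(1/L).
\]
We have $U^F\le\theta$ on the parabolic boundary of $[0,\tau_0]\times(Z+B_L)$. For large $M$, Lemma~\ref{lem:good} gives $U^F(\tau_0,Z)\le\Phi(Z)-2\eps L^2+O(L)$, a contradiction. The lower bound follows by reflection. \qed

\section{Uniqueness}

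In this section we assume~\eqref{eq:mild}.

\subsection{A Gronwall argument}\label{ssc:gronwall}

Strong solutions of~\eqref{eq:PDE} are unique, by the argument of~\cite{MT,RSS}. Let $u,\tilde u$ be two of them, $w:=u-\tilde u$, and $a:=\int_0^1W_0''(\tilde u+sw)\dd s\ge-\mu$. The monotonicity of $\mathfrak b$ gives $(\Delta w-aw)\dot w\ge0$. With $q=\max\{2,d\}$, the H\"older and Sobolev inequalities yield
\[
  \frac{\mathrm d}{\mathrm dt}\int_\Omega|\nabla w|^2+aw^2\dd x\le\int_\Omega\dot a\,w^2\dd x\le C\bigl(\|\dot u\|_{\Lrm^q}+\|\dot{\tilde u}\|_{\Lrm^q}\bigr)\|\nabla w\|_{\Lrm^2}^2 .
\]
The integral on the left is at least $(1-\mu C_P(\Omega)^2)\|\nabla w\|_{\Lrm^2}^2$, so $w=0$.

\subsection{A comparison principle}

An upper semicontinuous $u$ is a \emph{subsolution} with load $f$ if
\[
  \Delta\psi-W_0'(u)+f\ge\beta_0^-(\dot\psi)
\]
at every interior local maximum of $u-\psi$, for all $\psi\in\Crm^2$. \emph{Supersolutions} are lower semicontinuous and satisfy the reverse inequality, with $\beta_0^+$, at local minima. By~\eqref{eq:mild}, a multiple $\zeta$ of the first Dirichlet eigenfunction of a slightly larger domain satisfies
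\[
  \zeta>0,\qquad\Delta\zeta+\mu\zeta\le-1\qquad\text{on }\cl\Omega .
\]
The following lemma is close to the comparison results in~\cite{CD}.

\begin{lemma}\label{lem:comp}
Let $u$ be a bounded subsolution and $\tilde u$ a bounded supersolution on $[0,T']\times\cl\Omega$, with continuous loads satisfying $f-\tilde f\le k_0$, where $k_0\ge0$. If $u-\tilde u\le k_0\zeta$ for $t=0$ and on $\partial\Omega$, then the same holds for all $t<T'$.
\end{lemma}

\begin{proof}
Otherwise there are $\eta>0$ and $k_1>k_0$ such that, with $k(t):=k_1+\eta/(T'-t)$, the function $u-\tilde u-k\zeta$ has maximum $0$. This maximum is attained only in the interior. Maximize
\[
  u(t,x)-k(t)\zeta(x)-\tilde u(s,y)-\frac{|x-y|^2+|t-s|^2}{2\delta}.
\]
The theorem on sums~\cite[Lemma~3.1 and Theorem~3.2]{CIL} provides limiting jets of $u$ and $\tilde u$ at a maximum point, with time components $a,b$ and spatial Hessians $P,Q$ such that
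\[
  a-b=\dot k\zeta>0,\qquad\tr P\le\tr Q+k\Delta\zeta .
\]
The defining inequalities pass to limiting jets, since $\beta_0^-$ is lower and $\beta_0^+$ is upper semicontinuous. Thus
\[
  \tr P-W_0'(u)+f\ge\beta_0^-(a)\ge\beta_0^+(b)\ge\tr Q-W_0'(\tilde u)+\tilde f .
\]
As $\delta\to0$, $u(t,x)-\tilde u(s,y)-k(t)\zeta(x)\to0$. We obtain $0\le k(\Delta\zeta+\mu\zeta)+k_0\le k_0-k<0$, which is absurd.
\end{proof}

\section{Convergence}\label{sc:conv}

We extend $f$ by $f(T)$ for $t>T$, and let $\lambda$ range over a bounded set.

\subsection{A-priori estimates}

By (A2) and (A4), $u_0$ is Lipschitz. For an exterior ball $B_r(y)$ of fixed radius, the function $r^{-d}-|x-y|^{-d}$ is strictly superharmonic near $\cl\Omega$. By (A3), a large multiple of it, increased by $Ch$, is a supersolution of~\eqref{eq:micro} above the data. Together with the reflected bound this gives, for small $h$,
\begin{equation}\label{eq:bdry}
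  |u_{h,\lambda}(t,x)|\le C\bigl(\dist(x,\partial\Omega)+h\bigr),\qquad|\lambda\dot u_{h,\lambda}-\Delta_hu_{h,\lambda}|\le C .
\end{equation}
Multiply $u_{h,\lambda}$ by a cut-off function and apply Lemma~\ref{lem:heat} with $L=1/h$. This gives interior H\"older estimates. With~\eqref{eq:bdry} we obtain a modulus of continuity $\omega$, independent of $h$ and $\lambda$, such that
\begin{equation}\label{eq:equi}
  |u_{h,\lambda}(t,x)-u_{h,\lambda}(s,y)|\le\omega\bigl(|x-y|+|t-s|/\lambda+h\bigr).
\end{equation}

\begin{lemma}\label{lem:barrier}
Let $w\in\Crm(\cl\Omega)$ satisfy $w>u_0$ on $\cl\Omega$. Suppose that, for some $\eta>0$ and all $t\in[0,t_1]$, $\Delta w-W_0'(w)+f(t)\le F_+-\eta$ in distributions. Then $u_{h,\lambda}\le w$ on $[0,t_1]\times\Omega_h$ for all small $h$, uniformly in $\lambda$.
\end{lemma}

\begin{proof}
Let $2c:=\min(w-u_0)$. By~\eqref{eq:bdry}, the points where $u_{h,\lambda}\ge u_0+c$ lie in a fixed compact set $\Omega'\subset\Omega$ for small $h$. Put $\psi:=\tilde w-\delta(1+t_1-t)$, where $\tilde w$ mollifies a continuous extension of $w$. Choosing first $\delta$ and then the mollification radius small, we have $u_0+c<\psi<w$ on $[0,t_1]\times\cl\Omega$, and $\Delta\psi-W_0'(\psi)+f\le F_+-\eta/2$ on $[0,t_1]\times\Omega'$.

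If the lemma fails, there are $h_n\to0$, $\lambda_n\to\lambda$ and first contacts with $\psi$ converging to some $(t_0,x_0)\in[0,t_1]\times\Omega'$. Extend the solutions by $u_0$ for $t<0$; there they stay a fixed distance below $\psi$. Lemma~\ref{lem:touch} applies with $q=f(t_0,x_0)-W_0'(\psi(t_0,x_0))+\eta/4$ and small $r$. It gives $F_+-\eta/4\ge\beta_\lambda^-(\delta)\ge F_+$, a contradiction.
\end{proof}

\subsection{Identification of the limit}

\begin{lemma}\label{lem:ident}
Let $h_n\to0$ and $\lambda_n\to\lambda\ge0$. If $u_{h_n,\lambda_n}\to u$ uniformly, and $\dot u,\nabla^2u\in\Lrm^p_{\mathrm{loc}}$ for all $p<\infty$, then $\Delta u-W_0'(u)+f\in\beta_\lambda(\dot u)$ almost everywhere.
\end{lemma}

\begin{proof}
At almost every $(t_0,x_0)$, such a function equals its Taylor polynomial $P$, of first order in $t$ and second order in $x$, up to $o(|t-t_0|+|x-x_0|^2)$; see~\cite{CFKS}. Let $\psi:=P+\eta(|x-x_0|^2+t_0-t)$. Then $u-\psi$ has a strict maximum at $(t_0,x_0)$ on a small backward cylinder, and maximum points of $u_{h_n,\lambda_n}-\psi$ on this cylinder converge to it. Lemma~\ref{lem:touch} gives, at $(t_0,x_0)$,
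\[
  \Delta u+2d\eta-W_0'(u)+f+\eta\ge\beta_\lambda^-(\dot u-\eta).
\]
Let $\eta\downarrow0$ and use left-continuity. The upper bound follows by reflection.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:visc}}

By~\eqref{eq:bdry} and~\eqref{eq:equi}, a subsequence converges uniformly to a continuous $u$ with the correct initial and boundary values, and $\lambda\dot u-\Delta u\in\Lrm^\infty$. Parabolic regularity gives $\dot u,\nabla^2u\in\Lrm^p((0,T)\times\Omega)$ for all $p<\infty$. Lemma~\ref{lem:ident} and Section~\ref{ssc:gronwall} complete the proof. \qed

\subsection{Proof of Theorem~\ref{thm:strong}}

Let $\overline u(t,x)$ and $\underline u(t,x)$ be the upper and lower limits of $u_{h,\lambda}(s,y)$ as $(h,\lambda,s,y)\to(0,0,t,x)$. They are bounded and vanish on $\partial\Omega$. A strict local maximum of $\overline u-\psi$ is a limit of local maxima of $u_{h_n,\lambda_n}-\psi$, with converging values. So by Lemma~\ref{lem:touch}, $\overline u$ is a subsolution, and by reflection $\underline u$ is a supersolution. This holds for every $W_0$.

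Now assume~\eqref{eq:mild}, and let $\Lambda$ be the Lipschitz constant of $f$. Since $u_0$ is stable, Lemma~\ref{lem:barrier} applies to $w=u_0+(\Lambda t_1+\eta)\zeta$. With the reflected statement we get
\[
  u_0-\Lambda t\zeta\le\underline u(t)\le\overline u(t)\le u_0+\Lambda t\zeta .
\]
Lemma~\ref{lem:comp} gives $\overline u=\underline u=:u$. Hence $u$ is continuous and~\eqref{eq:conv} holds.

Applying Lemma~\ref{lem:comp} to $u$ and its time translates, we find $|u(t+s)-u(t)|\le\Lambda s\zeta$. As $\beta_0$ is bounded, it follows that $|\dot u-\Delta u|\le C$ in the viscosity sense, and therefore in distributions~\cite{Ishii}. So $\dot u,\Delta u\in\Lrm^\infty$, and $u\in\Lrm^\infty(0,T;\Wrm^{2,p}(\Omega))$ for all $p<\infty$. By Lemma~\ref{lem:ident} and Section~\ref{ssc:gronwall}, $u$ is the unique strong solution. This proves (i).

In (ii), the range of $u$ is a compact interval. Choose $\widetilde W_0$ equal to $W_0$ near this interval and satisfying (A3) and~\eqref{eq:mild}, with a slightly larger $\mu$. By (i), the solutions of~\eqref{eq:micro} for $\widetilde W_0$ converge uniformly to $u$. For small $h$ and $\lambda$ they therefore solve~\eqref{eq:micro} for $W_0$, and coincide with $u_{h,\lambda}$. \qed

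\subsection{Proof of Theorem~\ref{thm:jump}}

Let $\overline u,\underline u$ be as above. By~\eqref{eq:equi} they are equicontinuous in $x$. The reflected Lemma~\ref{lem:barrier}, applied to $u_0-\delta$ for small $\delta>0$, gives $\underline u\ge u_0$.

The supersolution $\underline u$ satisfies $\Delta\underline u-W_0'(\underline u)+f\le F_+$ in the viscosity sense. This inequality contains no time derivative, so it holds for each fixed time $t_0>0$, as one sees by subtracting $(t-t_0)^2/\delta$ from the test function and letting $\delta\to0$. By~\cite{Ishii} it holds in distributions. Thus $\underline u(t)\in\mathcal S(t)$ for $t>0$.

If $t<t_1<t'\le T$ and $w\in\mathcal S(t')$, then $w+\delta$ satisfies the hypotheses of Lemma~\ref{lem:barrier} for small $\delta$, because $f(t')-f(t_1)$ has a positive minimum. Hence
\[
  m(t)\le\underline u(t)\le\overline u(t)\le m(t')\qquad\text{for }0<t<t'\le T .
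\]
So $m$ and $\underline u$ are nondecreasing. By equicontinuity, $t\mapsto\underline u(t)$ is continuous in the maximum norm wherever the monotone function $t\mapsto\int_\Omega\underline u(t)\dd x$ is continuous. At those times $m(t+)=m(t)$. Whenever $m(t+)=m(t)$, we have $\overline u(t)=\underline u(t)=m(t)$, which implies uniform convergence. \qed

\section{Positivity of the friction}

We now prove Theorem~\ref{thm:pos}.

\subsection{Strong disorder}
In case (ii), choose $V(X)\in[0,1)$ with $g_X(V(X))=a$. Then $\Ncal V\ge a-2d$, so $(0,a-2d)\in\Gcal^+$ and $F_+=\beta^-(0+)\ge a-2d$. The law of the medium is invariant under reflection, so $F_-=-F_+$.

\subsection{The energy balance}
Assume the hypothesis of (i), which also holds in (iii). Let $F_+<F\le G+1$, and let $U=w_L$ be the obstacle solution for $(0,F)$. It is nondecreasing in time, so
\begin{equation}\label{eq:plus}
  \partial_\tau U=(\Delta U-g_X(U)+F)_+,\qquad\Delta U\ge-G-|F| .
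\end{equation}
Case (i) of Lemma~\ref{lem:dich} would give $F_+\ge F$. Hence $\liminf M_L>0$, and~\eqref{eq:mod} shows that
\[
  \Sigma_L:=\sum_{X\in B_L}\Ebb\,U(\infty,X)\ge c(F)L^{d+2}\qquad\text{for large }L,
\]
with $c(F)>0$. Testing~\eqref{eq:plus} with $\partial_\tau U$ and dropping the elastic energy gives
\begin{equation}\label{eq:energy}
  0\le\Ebb\sum_{X\in B_L}\int_0^\infty(\partial_\tau U)^2\dd\tau\le F\,\Sigma_L+CL^d .
\end{equation}
Therefore $F\ge0$, and so $F_+\ge0$. By reflection $F_-\le0$, which proves (i).

\subsection{A lower bound for the dissipation}
In case (iii) the constants below do not depend on $L$ or $F$. Fix a cube $B\subset B_L$ whose side is so large that its first Dirichlet eigenvalue is at most $\kappa/2$. Let $\varphi>0$ be the eigenfunction with $\sum_B\varphi=1$, and put $y_1:=a\min_B\varphi$ and $\delta:=y_1/8$. We claim that
\begin{equation}\label{eq:diss}
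  \Ebb\sum_{X\in B}\int_0^\infty(\partial_\tau U)^2\dd\tau\ge c\sum_{X\in B}\Ebb\,U(\infty,X)-C .
\end{equation}
Given this, tile $B_L$ by such cubes, up to $O(L^{d-1})$ sites. Then~\eqref{eq:energy} yields $F\Sigma_L\ge c\Sigma_L-CL^{d+1}$. Hence $F\ge c$, and $F_+\ge c>0$.

To prove~\eqref{eq:diss}, generate the wells at heights $r>0$ from independent Poisson processes of rate $\rho$, one for each site: a well starts at every Poisson point that is not covered by an earlier well. Up to time $\tau$, the dynamics has seen site $X$ only up to the height $U(\tau,X)$. At a stopping time, the Poisson points above the current heights therefore form fresh independent Poisson processes.

Fix a large $H\ge1$ and divide the evolution into rounds, the first starting at time $0$. For a round starting at time $\sigma$, let $\sigma'$ and $\sigma''$ be the first times at which $\max_B(U-U(\sigma))$ equals $H$ and $2H$. If $\sigma''<\infty$, the round is \emph{complete} and the next one starts at $\sigma''$. Call the round \emph{lucky} if $\sigma'=\infty$, or if every $X\in B$ has no Poisson point in $(U(\sigma,X),U(\sigma',X)]$ and at least one in $(U(\sigma',X),U(\sigma',X)+\delta]$. Given the past, a round is lucky with probability at least
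\[
  p:=\mathrm e^{-\rho H|B|}(1-\mathrm e^{-\rho\delta})^{|B|}>0 .
\]
At least $\max_BU(\infty,\cdot)/(2H)$ rounds are started, and all but the last are complete. So the expected number of complete lucky rounds is at least $p\,\Ebb\max_BU(\infty,\cdot)/(2H)-1$. It remains to show that each of them dissipates a fixed amount in $B$.

Suppose first that $\partial_\tau U(\sigma',X)\ge1$ for some $X\in B$. The neighbours of $X$ only move up. By~\eqref{eq:plus}, the speed of $X$ stays at least $1/2$ while it advances by $c_1:=(4d+2\operatorname{Lip}\gamma)^{-1}$, which takes time at most $1$. Either this happens within the round and dissipates at least $c_1/2$, or the round ends first. In the latter case some site has advanced by at least $H$ in time at most $1$, which dissipates at least $H^2$.

Suppose now that all speeds in $B$ are below $1$ at time $\sigma'$. By~\eqref{eq:plus}, $D:=U(\sigma')-U(\sigma)\ge0$ satisfies $\Delta D\le C$ in $B$. Hence $D(Y)\le2dD(X)+C$ for neighbours $X,Y\in B$. Since $\max_BD=H$, we get $\min_BD\ge1$ if $H$ was fixed large enough. As the round is lucky, at time $\sigma'$ all sites of $B$ are outside the wells, and each has a well starting at most $\delta$ ahead.

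Put $V:=U-U(\sigma')\ge0$. The sites of $B$ have left the obstacle, and $\partial_\tau U(\sigma')\ge0$. So, until $\max_BV$ reaches $a\le H$,
\[
  \partial_\tau V\ge\Delta V+\kappa(V-\delta)\qquad\text{in }B .
\]
During this time the nondecreasing function $y:=\sum_B\varphi V$ rises from $0$ to at least $y_1$, and $\partial_\tau y\ge\kappa y/2-\kappa\delta$. Consequently
\[
  \sum_{X\in B}\int_{\sigma'}^{\sigma''}(\partial_\tau U)^2\dd\tau\ge\int_{\sigma'}^{\sigma''}(\partial_\tau y)^2\dd\tau\ge\int_0^{y_1}\Bigl(\frac{\kappa y}{2}-\kappa\delta\Bigr)\dd y=\frac{\kappa y_1^2}{8}.
\]
This proves~\eqref{eq:diss} and Theorem~\ref{thm:pos}. \qed

\appendix

\section{An estimate for the discrete heat equation}

Here $\nabla$ and $\operatorname{div}$ denote lattice differences.

\begin{lemma}\label{lem:heat}
Let $L\ge1$, and let $w$ satisfy $\partial_\tau w-\Delta w=a+\operatorname{div}b$ on $[0,\infty)\times\Z^d$, with $|w|\le L^2$, $|\nabla w(0)|\le L$, $|a|\le1$ and $|b|\le L$. Then
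\[
  |w(\tau,X)-w(\sigma,Y)|\le C(d)L^{3/2}\bigl(|X-Y|+|\tau-\sigma|^{1/2}\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
The lattice heat kernel $P_s$ satisfies the standard bounds $\|\nabla^jP_s\|_{\ell^1}\le Cs^{-j/2}$ for $j\le2$, and $\sum_X|X|P_s(X)\le Cs^{1/2}$. We may assume that $r:=|X-Y|$ and $|\tau-\sigma|^{1/2}$ are at most $L$. Duhamel's formula over a time interval of length $\min\{\tau,L^2\}$ gives
\[
  |w(\tau,X)-w(\tau,Y)|\le CLr+C\int_0^{L^2}\frac{r}{\sqrt s}+L\min\Bigl\{\frac{1}{\sqrt s},\frac rs\Bigr\}\dd s\le CL^{3/2}r^{1/2}.
\]
It also gives $w(\tau+s)=P_s*w(\tau)+O(s+L\sqrt s)$. By the spatial estimate, $|P_s*w(\tau)-w(\tau)|\le CL^{3/2}s^{1/4}$, and the claim follows.
\end{proof}

\end{document}
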